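# The zero–one law in inhomogeneous Diophantine approximation, and Khintchine's theorem with moving targets

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every function $\psi\ge0$ and every real sequence $(\gamma_q)$, the set of $x\in[0,1]$ with $\|qx-\gamma_q\|<\psi(q)$ for infinitely many $q$ has measure $0$ or $1$. The same holds with coprime numerators, and for weighted and multiplicative approximation of systems of linear forms. We also prove Khintchine's theorem with moving targets, conjectured by Hauke and Ramírez, in asymptotic form with a power saving. Finally, we remove monotonicity from the moving-target Khintchine–Groshev theorem in all remaining cases where this is possible, proving a conjecture of Allen and Ramírez.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$. Let $\lambda$ denote Haar probability measure on any torus, $|\cdot|$ the supremum norm, and $\|\cdot\|$ the distance to the nearest integer point.

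### 1.1. Zero–one laws

Consider the set of $x\in\mathbb T$ for which
$$|qx+a-\gamma|<\psi(q)$$
has infinitely many solutions $(a,q)\in\mathbb Z\times\mathbb N$. For $\gamma=0$, Cassels [C] proved that this set has measure $0$ or $1$. Gallagher [G1] proved the same under the restriction $\gcd(a,q)=1$. Beresnevich and Velani [BV], Beresnevich, Haynes and Velani [BHV], and Li [L] extended these laws to systems of linear forms and to weighted and multiplicative approximation.

These results are all homogeneous. They rest on the ergodicity of maps such as $x\mapsto kx$, which replace $\gamma$ by $k\gamma$. Ramírez [R] obtained partial inhomogeneous substitutes, and Beresnevich, Hauke and Velani [BHaV] developed Borel–Cantelli lemmas that give full measure when no zero–one law is available. To my knowledge, a zero–one law valid for all $\psi$ was not known for any irrational $\gamma$.

Li [L, §5.3] asked whether the measure is independent of the shift, which would have implied such a law. Independence fails: compare the theorem of Koukoulopoulos and Maynard [KM] with the counterexamples to the inhomogeneous Duffin–Schaeffer conjecture [HMP, HL]. We show that the zero–one law nevertheless holds, even with polynomially many moving targets for each denominator.

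For a divisor $e$ of $q$ and any interval $I\subset\mathbb R$, put
$$A(q,e,I)=\{x\in\mathbb T:\ qx+a\in I\text{ for some }a\in\mathbb Z\text{ with }\gcd(a,e)=1\}.$$
This is a union of at most $q$ arcs.

**Theorem 1.** *Let $C\ge1$. For each $q\ge2$, let $A_q$ be a union of at most $q^C$ sets of the form $A(q,e,I)$. Put $Q_j=2^{2^j}$ and $E_j=\bigcup_{Q_j<q\le Q_j^2}A_q$. Then*
$$\lambda\Big(\limsup_{q\to\infty}A_q\Big)=\begin{cases}0&\text{if }\sum_j\lambda(E_j)<\infty,\\ 1&\text{if }\sum_j\lambda(E_j)=\infty.\end{cases}$$

Taking $I=(\gamma_q-\psi(q),\gamma_q+\psi(q))$, with $e=1$ or $e=q$, gives the inhomogeneous versions of the laws of Cassels and Gallagher. The polynomial bound is best possible: Section 4 shows that the zero–one law fails if $C$ is replaced by any function tending to infinity.

Call a Borel set $K\subset\mathbb R^m$ *solid* if $\mathbf y\in K$ and $|y_j'|\le|y_j|$ for all $j$ imply $\mathbf y'\in K$. The boxes $\{|y_j|<\psi_j\text{ for all }j\}$ and the regions $\{\prod_j|y_j|<\psi\}$ are solid.

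**Theorem 2.** *Let $n,m\ge1$. For each $\mathbf q\in\mathbb Z^n\setminus\{0\}$, let $\gamma_{\mathbf q}\in\mathbb R^m$ and let $K_{\mathbf q}\subset\mathbb R^m$ be solid. Let $W$ be the set of $X\in\mathbb T^{n\times m}$ such that, for infinitely many $\mathbf q$, there is $\mathbf p\in\mathbb Z^m$ with*
$$\mathbf qX+\mathbf p-\gamma_{\mathbf q}\in K_{\mathbf q}.$$
*Then $\lambda(W)\in\{0,1\}$. The same holds if we require $\gcd(p_j,\mathbf q)=1$ for every $j$, or if we require $\gcd(\mathbf p,\mathbf q)=1$.*

This covers all six inhomogeneous families in [L, §5.3]. Li counts pairs $(\mathbf q,\mathbf p)$ instead of vectors $\mathbf q$. That matters only in the multiplicative case, on the null set where a factor vanishes.

### 1.2. Moving targets

Szüsz [Sz] proved Khintchine's theorem for a fixed shift, and Schmidt [S] proved the corresponding asymptotic formula. Hauke and Ramírez [HR, Conjecture 2] conjectured that Khintchine's theorem remains true when the shift varies arbitrarily with $q$. Michaud and Ramírez [MR] proved this under an extra divergence hypothesis, and also for targets with finitely many centres. We prove the conjecture in a stronger form.

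**Theorem 3.** *Let $\psi:\mathbb N\to[0,1]$ be non-increasing, with $\Psi(Q)=\sum_{q\le Q}\psi(q)\to\infty$. Let $I_q\subset\mathbb T$ be arbitrary arcs with $\lambda(I_q)\le\psi(q)$. Then, for almost every $x$, as $Q\to\infty$,*
$$\#\{q\le Q:\ qx\in I_q\}=\sum_{q\le Q}\lambda(I_q)+O\big(\Psi(Q)^{1-1/4000}\big).$$
*In particular, for every sequence $(\gamma_q)$, almost every $x$ satisfies $\|qx-\gamma_q\|<\psi(q)$ infinitely often.*

In higher dimensions monotonicity is unnecessary.

**Theorem 4.** *Let $\psi:\mathbb Z^n\setminus\{0\}\to[0,\infty)$, and let the shifts $\gamma_{\mathbf q}\in\mathbb R^m$ be arbitrary. Suppose that either*

*(a) $m\ge2$; or*

*(b) $m=1$, $n\ge2$, and $\psi(\mathbf q)$ depends only on $|\mathbf q|$.*

*Then the set of $X\in\mathbb T^{n\times m}$ with $\|\mathbf qX-\gamma_{\mathbf q}\|<\psi(\mathbf q)$ for infinitely many $\mathbf q$ has measure $1$ if $\sum_{\mathbf q}\psi(\mathbf q)^m=\infty$, and measure $0$ otherwise.*

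The Duffin–Schaeffer counterexample shows that neither of the restrictions imposed for $m=1$ can be dropped.

For targets depending only on $|\mathbf q|$, Allen and Ramírez [AR] proved Theorem 4 when $nm\ge3$, and conjectured it for $nm=2$ [AR, Conjecture 2]. For a *fixed* shift, Kim [K] settled $(n,m)=(2,1)$, and Allen, Hauke-Treuer and Ramírez [AHR] recently settled $(n,m)=(1,2)$. Case (a) with $n\ge2$, general $\psi$ and moving targets is listed as open in [HR, Table 1].

A proof of the weak inhomogeneous Duffin–Schaeffer conjecture has been announced in [O], a preprint I know only through citations. That conjecture gives a sufficient condition for full measure with a fixed shift. We do not use it, and we do not settle its moving-target version [HR, Question 1].

### 1.3. Method and notation

There are two main ideas.

First, we group denominators by a common divisor $d$ and take the union within each group *before* computing a variance. We know almost nothing about such a union, except that its Fourier coefficients are supported on multiples of $d$. With the weights in Chebyshev's identity $\sum_{d\mid q}\Lambda(d)=\log q$, this is enough. The weighting is reminiscent of Gallagher's larger sieve [G2]. Doubly exponential blocks appear in [HPV].

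Second, very small overlaps are rigid: four of them arranged in a cycle satisfy an exact relation. A Kővári–Sós–Turán count then shows that such overlaps can be removed cheaply. This replaces the usual passage to reduced fractions.

The one specialised external result we use is a bound of Dyer and Harman, needed only for Theorem 4.

Put $H_d=(d^{-1}\mathbb Z/\mathbb Z)^m$, where $m=1$ unless we are working in $\mathbb T^m$. If $f$ on $\mathbb T$ is $H_d$-invariant, then $\hat f(\xi)=0$ unless $d\mid\xi$. If $f$ has total variation at most $V$, then $|\hat f(\xi)|\le V/|\xi|$, and so
$$\Big(\sum_{|\xi|>Y}|\hat f(\xi)|^2\Big)^{1/2}\ll VY^{-1/2}\qquad(Y\ge1).\tag{1}$$

## 2. Proof of Theorem 1

The convergence case is the Borel–Cantelli lemma. Assume that $\sum_j\lambda(E_j)=\infty$, and write $L_j=\log Q_j$.

**Step 1: periodic sets.** For a prime power $d=p^k$, put $d^*=p$ if $k=1$, and $d^*=p^{k-1}$ if $k\ge2$. Define the $H_{d^*}$-invariant set
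$$G_{j,d}=H_{d^*}+\bigcup_{Q_j<q\le Q_j^2,\ d\mid q}A_q .$$
We claim that
$$\lambda(G_{j,d}\setminus E_j)\le\frac{\lambda(G_{j,d})}{d},\qquad\text{and hence}\qquad\lambda(G_{j,d})\le2\lambda(E_j).\tag{2}$$

Let $d\mid q$, and let $x\in A(q,e,I)$ with numerator $a$. The point $x+h/d^*$ satisfies the same interval condition with numerator $a'=a-hq/d^*$.

If $p^2\mid q$, then $a'\equiv a$ modulo every prime dividing $q$, so $x+H_{d^*}\subset A_q$. Otherwise $d=p$. Then $a'\equiv a$ modulo every other prime dividing $q$, and $p\mid a'$ for exactly one $h$ modulo $p$.

Thus $G_{j,d}\subset E_j$ when $k\ge2$. When $d=p$, each coset of $H_p$ in $G_{j,p}$ has at most one point outside $E_j$. This proves (2).

**Step 2: a majorant.** Put
$$F_j=\sum_d\frac{\Lambda(d)}{L_j}\mathbf 1_{G_{j,d}},\qquad\mu_j=\int F_j ,$$
where $d$ runs over prime powers up to $Q_j^2$. If $x\in A_q$ with $Q_j<q\le Q_j^2$, then
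$$F_j(x)\ge\frac1{L_j}\sum_{d\mid q}\Lambda(d)=\frac{\log q}{L_j}\ge1.$$
Hence $\mu_j\ge\lambda(E_j)$, and $\sum_j\mu_j=\infty$.

Almost all the mass of $F_j$ lies on $E_j$. Indeed, using (2) and splitting the sum at $d=L_j$,
$$\int_{\mathbb T\setminus E_j}F_j\le\sum_d\frac{\Lambda(d)}{dL_j}\lambda(G_{j,d})\le\frac{2\mu_j}{L_j}\sum_{d\le L_j}\frac{\Lambda(d)}d+\frac{\mu_j}{L_j}=o(\mu_j).\tag{3}$$

**Step 3: the variance.** Each $G_{j,d}$ is a union of at most $Q_j^{2C+6}$ arcs, so $F_j$ has total variation $O(Q_j^{2C+8})$. Put $B=4C+18$, and let $P_j$ be the part of the Fourier series of $F_j$ with $0<|\xi|\le Q_j^B$. By (1),
$$\|F_j-\mu_j-P_j\|_2\ll Q_j^{-1}.\tag{4}$$

Fix $\xi\ne0$. The set $G_{j,d}$ contributes to $\hat P_j(\xi)$ only if $d^*\mid\xi$ and $L_j\ge B^{-1}\log|\xi|$. We have $\sum_{d:\,d^*\mid\xi}\Lambda(d)\le2\log|\xi|$ and $L_{j+1}=2L_j$. The total weight $\sum\Lambda(d)/L_j$ of the contributing pairs $(j,d)$ is therefore at most
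$$\sum_{j:\ L_j\ge B^{-1}\log|\xi|}\frac{2\log|\xi|}{L_j}\le4B.$$
For any finite set $\mathcal J$ of indices, Cauchy–Schwarz now gives
$$\Big|\sum_{j\in\mathcal J}\hat P_j(\xi)\Big|^2\le4B\sum_{j\in\mathcal J}\sum_d\frac{\Lambda(d)}{L_j}\big|\hat{\mathbf 1}_{G_{j,d}}(\xi)\big|^2.$$
Sum over $\xi$ and apply Parseval's identity and (4). With $M=\sum_{j\in\mathcal J}\mu_j$, we obtain
$$\Big\|\sum_{j\in\mathcal J}F_j-M\Big\|_2\le2\sqrt{BM}+O(1).\tag{5}$$

**Step 4: conclusion.** Fix $J_0$ and let $Z=\mathbb T\setminus\bigcup_{j\ge J_0}E_j$. Take $\mathcal J=\{J_0,\dots,J\}$ and let $J\to\infty$, so that $M\to\infty$. By (5) and (3),
$$M\lambda(Z)\le\sum_{j\in\mathcal J}\int_ZF_j+O(\sqrt M+1)=o(M).$$
Thus $\lambda(Z)=0$ for every $J_0$, and $\limsup A_q$ has full measure. ∎

## 3. Proof of Theorem 2

We follow the cross fibering strategy of [BHV], with the treatment of coprimality from [L].

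Split the vectors $\mathbf q$ into $2n$ classes according to the position and sign of a coordinate of largest modulus. The set $W$ is the union of the limsup sets of these classes, so it suffices to treat one class. After permuting coordinates, and negating $(\mathbf q,\mathbf p,\gamma_{\mathbf q})$ if necessary, we may assume that $q_1=|\mathbf q|$.

Let $V\in GL_n(\mathbb Z)$ have columns $\mathbf e_1,\ 2\mathbf e_1+\mathbf e_2,\ \dots,\ 2\mathbf e_1+\mathbf e_n$. The substitution $X=VX'$ preserves measure and replaces $\mathbf q$ by $\mathbf qV$. This vector has the same greatest common divisor as $\mathbf q$, and all its coordinates lie in $[|\mathbf q|,3|\mathbf q|]$. We may therefore assume that every $\mathbf q$ in use has positive coordinates, each at most three times any other.

Fix real representatives of all entries of $X$ except $x=X_{ij}$. For each $q$, at most $(3q)^{n-1}$ of our vectors have $q_i=q$. Take one of them, and fix a permitted choice of $(p_k)_{k\ne j}$.

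By solidity, the remaining conditions say that $qx+p_j$ lies in an interval and that $\gcd(p_j,e)=1$. In the three versions of the theorem, respectively,
$$e=1,\qquad e=\gcd(\mathbf q),\qquad e=\gcd\big(\mathbf q,(p_k)_{k\ne j}\big).$$
In each case $e\mid q$. The interval, which may be empty or all of $\mathbb R$, is symmetric about a point that does not depend on $(p_k)_{k\ne j}$. So for each $e$, the union of the corresponding intervals is again an interval.

The fibre of $W$ is thus $\limsup A_q$, where $A_q$ is a union of at most $q(3q)^{n-1}$ sets $A(q,e,I)$. By Theorem 1 it has measure $0$ or $1$.

It follows that $\mathbf 1_W$ agrees almost everywhere with its average over any one entry $X_{ij}$. Hence all its Fourier coefficients at nonzero frequencies vanish, and $\mathbf 1_W$ is almost everywhere constant. ∎

## 4. The polynomial bound is sharp

**Proposition 5.** *Let $\omega(q)\to\infty$ and let $I\subset\mathbb T$ be an arc. There are $H_q$-invariant sets $A_q$, each a union of at most $q^{\omega(q)}$ arcs, such that $\limsup A_q=I$ up to a null set.*

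Such an $A_q$ is a union of at most $q^{\omega(q)}$ sets $A(q,1,J)$. The construction adapts the checksum strategy for Ebert's hat-guessing puzzle.

*Proof.* Fix $k\ge2$. Take $t$ large in terms of $k$, then $P$ large in terms of $t$, and choose distinct primes $p_1,\dots,p_t\in[P,2P]$. Let $N$ be their product. A uniformly random $y\in H_N$ is uniquely a sum $\sum_i y_i$, where the $y_i\in H_{p_i}$ are independent and uniform.

Let $b_i=1$ if $y_i\in[0,1/k)$, and $b_i=0$ otherwise. Put $h(y)=\sum_i ib_i\bmod k$, and choose a residue $h_0$ with $\Pr(h=h_0)\le1/k$. The set
$$Z_i=\{y\in H_N:\ h(y)-ib_i\equiv h_0 \pmod k,\ \ y-y_i\in I\}$$
is $H_{p_i}$-invariant, because its definition does not depend on $y_i$.

Outside an event of probability $O(1/k)$, the following all hold:

- $h(y)\ne h_0$;
- $y$ is at distance more than $1/k$ from the endpoints of $I$;
- every residue class modulo $k$ contains an index $i$ with $b_i=1$.

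Consider such a $y$. If $y\in Z_i$, then $b_i=1$, and so $y\in I$. Conversely, if $y\in I$, choose $i\equiv h(y)-h_0\pmod k$ with $b_i=1$. Then $y\in Z_i$.

Put $A_{p_i}=Z_i+[0,1/N)$. For large $P$, this is a union of at most $N\le p_i^{2t}\le p_i^{\omega(p_i)}$ arcs, and $\lambda\big(I\,\triangle\bigcup_iA_{p_i}\big)\ll1/k$.

Carry out this construction for $k=2,4,8,\dots$, with disjoint ranges of primes, and let all other $A_q$ be empty. The Borel–Cantelli lemma completes the proof. ∎

## 5. A four-cycle lemma

Let $B_u\subset\mathbb T^m$ be an open ball of radius $\rho_u\le1/2$ in the supremum metric, and put $D_u=\{y\in\mathbb T^m:uy\in B_u\}$. This set is a disjoint union of $u^m$ balls of radius $\rho_u/u$, which we call *cells*. Their centres form a coset of $H_u$.

**Lemma 6.** *Let $U\ge1$. Let $\mathcal E$ be a set of coprime pairs of positive integers $(u,v)$, each satisfying*
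$$U<u\le2U,\qquad v<u,\qquad\rho_u,\rho_v\le(4U)^{-4}.$$
*Let $t_u$ be the number of cells of $D_u$ that meet some $D_v$ with $(u,v)\in\mathcal E$. Then there are sets $N_u\subset\{v:(u,v)\in\mathcal E\}$ such that, for all $u,u'$,*
$$|N_u|=t_u,\qquad|N_u\cap N_{u'}|\le\gcd(u,u')^m.\tag{6}$$
*If $m=1$, then*
$$\sum_{U<u\le2U}\frac{t_u}u\ll U^{2/3}.\tag{7}$$

*Proof.* Put $\varepsilon=(4U)^{-4}$. If $(u,v)\in\mathcal E$, intersecting cells of $D_u$ and $D_v$ have centres within $2\varepsilon$ of each other.

First, $D_v$ meets at most one cell of $D_u$. To see this, take two intersections. Let $h_u\in H_u$ and $h_v\in H_v$ be the differences of the corresponding centres, with signs chosen so that $\|h_u+h_v\|\le4\varepsilon<1/(uv)$. Then $h_u+h_v=0$, and coprimality gives $h_u=0$.

For each of the $t_u$ cells, choose one $v$ with $(u,v)\in\mathcal E$ such that $D_v$ meets it. These $v$ are distinct, and we let $N_u$ be the set of them.

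Let $v,v'\in N_u\cap N_{u'}$, and let $h_u\in H_u$ be the difference of the centres of the cells of $D_u$ assigned to $v$ and $v'$. Going round the cycle $D_u,D_v,D_{u'},D_{v'}$, we find $h_v\in H_v$, $h_{u'}\in H_{u'}$ and $h_{v'}\in H_{v'}$ with
$$\|h_u+h_v+h_{u'}+h_{v'}\|\le8\varepsilon<(2U)^{-4}.$$
This sum lies in $H_{uvu'v'}$, so it is zero. Since $\gcd(uu',vv')=1$, we get $h_u+h_{u'}=0$, and therefore $h_u\in H_{\gcd(u,u')}$.

So the elements of $N_u\cap N_{u'}$ correspond to distinct centres in a single coset of $H_{\gcd(u,u')}$. This proves (6).

When $m=1$, Cauchy–Schwarz gives
$$\Big(\sum_ut_u\Big)^2=\Big(\sum_{v\le2U}\#\{u:v\in N_u\}\Big)^2\le2U\sum_{u,u'\le2U}\gcd(u,u')\ll U^3\log(2U),$$
which implies (7). ∎

## 6. Proof of Theorem 3

We may take the arcs to be open. Put $A_q=\{x:qx\in I_q\}$ and $R_Q=\sum_{q\le Q}\mathbf 1_{A_q}$. Fix $Q$ with $T=\Psi(Q)$ large. We shall prove that
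$$\Big\|R_Q-\int R_Q\Big\|_1\ll T^{1-1/1000}.\tag{8}$$

In Steps 1–4, all denominators are at most $Q$. Monotonicity is used in two ways. It gives $\psi(q)\le T/q$. By partial summation, it also gives, for $a_q\ge0$,
$$\sum_{q\le y}a_q\le\theta y\ \text{ for all }y\quad\Longrightarrow\quad\sum_{q\le Q}a_q\psi(q)\le\theta T.\tag{9}$$

**Step 1: small denominators.** The function $f=\sum_{q\le T^4}\mathbf 1_{A_q}$ has total variation $O(T^8)$. Let $\tau$ be the divisor function. By Cauchy–Schwarz,
$$|\hat f(\xi)|^2\le\tau(|\xi|)\sum_{q\le T^4}|\hat{\mathbf 1}_{A_q}(\xi)|^2\qquad(\xi\ne0).$$
For $|\xi|\le T^{16}$ we have $\tau(|\xi|)\ll T^{1/2}$. Parseval and (1) therefore give $\|f-\int f\|_2\ll T^{3/4}$.

**Step 2: discarding atypical denominators.** Divide the remaining $q$ into blocks $X_j<q\le X_j^2$, where $X_j=T^{4\cdot2^j}$ for $j\ge0$. Put
$$k=\frac{\log T}{100},\qquad z_j=X_j^{1/k}\ge e^{400}.$$
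In block $j$, write $q=s\ell$, where all prime factors of $s=s(q)$ are at most $z_j$ and all those of $\ell$ exceed $z_j$. Call $q$ *good* if $s\le X_j^{1/10}$, and *bad* otherwise.

We count bad $q$ by Rankin's method. Put $\eta=1/\log z_j$. Then $s^\eta=\sum_{d\mid s}h(d)$, where $h$ is multiplicative and
$$0\le h(p^a)=p^{a\eta}-p^{(a-1)\eta}\le\eta p^{a\eta}\log p.$$
Hence
$$\sum_{q\le y}s(q)^\eta\le y\prod_{p\le z_j}\Big(1+O\Big(\frac{\eta\log p}p\Big)\Big)\ll y.$$
Since $X_j^{\eta/10}=T^{1/1000}$, block $j$ contains $O(\min(y,X_j^2)\,T^{-1/1000})$ bad integers up to $y$. Summing over the blocks with $X_j<y$ gives $O(yT^{-1/1000})$. By (9),
$$\sum_{q\text{ bad}}\lambda(A_q)\ll T^{1-1/1000}.\tag{10}$$

**Step 3: capping the multiplicity.** A *cluster* consists of the good $q$ with given $j$ and $\ell$. Let $U_0\asymp T^{1/10}$ be a power of $2$. For each cluster put
$$F_{j,\ell}=\sum_{q\text{ in the cluster}}\mathbf 1_{A_q},\qquad f_{j,\ell}=\min(F_{j,\ell},U_0^2).$$
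Both functions are $H_\ell$-invariant.

For good $q$, let $Z_q$ be the set of $x\in A_q$ that also lie in $A_r$ for some $r<q$ in the same cluster with $q/\gcd(q,r)>U_0$.

Given $x$ and a cluster, at most $U_0^2$ of its members $q$ have $x\in A_q\setminus Z_q$. Indeed, if $q$ is the largest such member, every other one is $qv/u$ with $v<u\le U_0$. Consequently
$$\sum_{j,\ell}\|F_{j,\ell}-f_{j,\ell}\|_1\le\sum_{q\text{ good}}\lambda(Z_q).\tag{11}$$

Fix $g\in\mathbb N$ and a power of two $U\ge U_0$. Let $\mathcal E$ consist of the coprime pairs $(u,v)$, with $U<u\le2U$ and $v<u$, for which $gu$ and $gv$ belong to a common cluster.

If that cluster has parameters $(j,\ell)$, then $\ell\mid g$, so $u\le X_j^{1/10}$. Therefore
$$\psi(gu),\ \psi(gv)\le T/X_j\le X_j^{-3/4}\le u^{-7}\le(4U)^{-4}.$$
So Lemma 6 applies with $B_u=I_{gu}$. Denote its cell counts by $t_{g,u}$. The map $x\mapsto gx$ preserves measure, so
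$$\lambda(Z_q)\le a_q\psi(q),\qquad\text{where}\quad a_q=\sum_{gu=q,\ u>U_0}\frac{t_{g,u}}u.$$
By (7), with $U$ running over powers of two,
$$\sum_{q\le y}a_q\ll\sum_{U\ge U_0}\frac yU\,U^{2/3}\ll yU_0^{-1/3}.$$
By (9), the right side of (11) is $O(T^{1-1/30})$.

**Step 4: the variance.** The function $f_j=\sum_\ell f_{j,\ell}$ has total variation $O(X_j^4)$. By (1), its frequencies $|\xi|>X_j^{10}$ contribute $O(X_j^{-1})$ in $L^2$ norm. Every $\ell$ occurring in block $j$ is at least $X_j^{9/10}$, so the remaining nonzero frequencies satisfy
$$X_j^{9/10}\le|\xi|\le X_j^{10}.$$

A given $\xi$ lies in this range for at most four values of $j$. For each such $j$, it has at most $10k$ prime factors exceeding $z_j$, counted with multiplicity. It is therefore divisible by at most $2^{10k}\le T^{1/10}$ of the numbers $\ell$. Cauchy–Schwarz and Parseval give
$$\Big\|\sum_j\Big(f_j-\int f_j\Big)\Big\|_2^2\ll1+T^{1/10}\sum_{j,\ell}\|f_{j,\ell}\|_2^2\ll T^{1/10}U_0^2\,T\ll T^{13/10}.$$
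Together with Step 1, (10) and (11), this proves (8).

**Step 5: conclusion.** Let $Q^{(i)}$ be the least $Q$ with $\Psi(Q)\ge i^{4000}$. Then $T_i=\Psi(Q^{(i)})=i^{4000}+O(1)$. By (8) and Markov's inequality, the set where
$$\Big|R_{Q^{(i)}}-\int R_{Q^{(i)}}\Big|>T_i^{1-1/2000}$$
has measure $O(i^{-2})$. Almost every $x$ lies in only finitely many of these sets.

Finally, $R_Q$ and $\int R_Q$ are non-decreasing in $Q$. Between $Q^{(i)}$ and $Q^{(i+1)}$, the integral increases by at most $T_{i+1}-T_i\ll T_i^{1-1/4000}$. The theorem follows. ∎

## 7. Proof of Theorem 4

We use the following bound of Dyer and Harman [DH]. It is stated in this weighted form in [HTR, Theorem DH], where it is put to a similar use. For every $\epsilon>0$, every finite $\mathcal M\subset\mathbb N$ and all $w_q\in[0,1]$,
$$\sum_{q,r\in\mathcal M}\frac{\gcd(q,r)}{\sqrt{qr}}\sqrt{w_qw_r}\ll_\epsilon|\mathcal M|^\epsilon\sum_{q\in\mathcal M}w_q.\tag{12}$$
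We also use the Cauchy–Schwarz inequality in the form
$$\lambda\Big(\bigcup_iA_i\Big)\ge\frac{\big(\sum_i\lambda(A_i)\big)^2}{\sum_{i,j}\lambda(A_i\cap A_j)}.\tag{13}$$
Implied constants in this section may depend on $n$ and $m$.

**Proposition 7.** *Let $nm>1$. Let $S\subset\mathbb N$, let $0<\psi_q\le1/2$ for $q\in S$, and put*
$$w_q=q^{n-1}\psi_q^m,\qquad w=\sum_{q\in S}w_q.$$
*For each integer vector $\mathbf q=(q,b_2,\dots,b_n)$ with $q\in S$ and $1\le b_i\le q$, let $B_{\mathbf q}\subset\mathbb T^m$ be any open ball of radius $\psi_q$. Put $A_{\mathbf q}=\{X:\mathbf qX\in B_{\mathbf q}\}$. Then*
$$\lambda\Big(\bigcup_{\mathbf q}A_{\mathbf q}\Big)\gg\min(1,w).$$

*Proof.* By passing to a finite subset and shrinking the balls, we may assume that $S$ is finite and $w\le1$. Note that $\sum_{\mathbf q}\lambda(A_{\mathbf q})=2^mw$.

**Overlaps.** If $\mathbf q$ and $\mathbf r$ are not parallel, then $X\mapsto(\mathbf qX,\mathbf rX)$ is a surjective homomorphism of tori. So $A_{\mathbf q}$ and $A_{\mathbf r}$ are independent. This covers distinct vectors with the same first coordinate.

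For $q>r$ in $S$, write $g=\gcd(q,r)$, $q=gu$ and $r=gv$. The parallel pairs with first coordinates $q,r$ are $(u\mathbf g,v\mathbf g)$, where $\mathbf g=(g,c_2,\dots,c_n)$ and $1\le c_i\le g$. There are $g^{n-1}$ of them.

For such a pair, substitute $y=\mathbf gX$ and use the notation of Section 5. In each coordinate, the differences between cell centres of $D_u$ and $D_v$ run once through a coset of $(uv)^{-1}\mathbb Z/\mathbb Z$. Counting the differences small enough to give an intersection yields
$$\lambda(A_{u\mathbf g}\cap A_{v\mathbf g})\le\Big(8\psi_q\psi_r+2\min\Big(\frac{\psi_q}u,\frac{\psi_r}v\Big)\Big)^m.$$
The sum of all overlaps with first coordinates $q,r$ is therefore $O(w_qw_r+\Delta(q,r))$, where
$$\Delta(q,r)=\min\Big(\frac{w_q}{u^\kappa},\frac{w_r}{v^\kappa}\Big),\qquad\kappa=n+m-1.$$
The pair $(q,r)$ is determined by $(u,v)$ together with either $q$ or $r$.

If $\kappa\ge3$, then $\sum\Delta(q,r)\le w\sum_uu^{1-\kappa}\ll w$, and (13) finishes the proof. Assume from now on that $\kappa=2$, so that $m\le2$.

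Let $U_0\ge4$ be a power of two, to be fixed below. Call $(q,r)$ *rigid* if
$$u>U_0,\qquad u^{-1/4}\le w_r/w_q\le u^{1/4},\qquad w_q\le u^{-20}.$$

**Non-rigid pairs.** We show that these contribute $O_{U_0}(w)$ to $\sum\Delta(q,r)$. There are four cases.

1. Pairs with $u\le U_0$ contribute at most $w\sum_{u\le U_0}1/u$.

2. If $w_q<u^{-1/4}w_r$, then $\Delta(q,r)\le w_ru^{-9/4}$. These pairs contribute at most $w\sum_uu^{-5/4}$.

3. If $w_r<u^{-1/4}w_q$, then $\Delta(q,r)\le w_q\min(u^{-2},u^{-1/4}v^{-2})$. Splitting at $v=u^{7/8}$, the sum over $v$ is $O(w_qu^{-9/8})$. These pairs contribute $O(w)$.

4. The remaining non-rigid pairs have $w_q>u^{-20}$ and $w_r>u^{-21}$. Restrict to $U<u\le2U$. Since $w\le1$, both $q$ and $r$ lie in the set $\mathcal M=\{s\in S:w_s>(2U)^{-21}\}$, which has at most $(2U)^{21}$ elements. Also
$$\Delta(q,r)\le\frac{\sqrt{w_qw_r}}{uv}\le U^{-1/2}\,\frac{\gcd(q,r)}{\sqrt{qr}}\sqrt{w_qw_r}.$$
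By (12) with $\epsilon=1/84$, the contribution is $O(U^{-1/4}w)$. Summing over powers of two $U$ gives $O(w)$.

**Rigid pairs.** We remove their overlaps. Fix $\mathbf g$ and a power of two $U\ge U_0$. Let $\mathcal E$ be the set of coprime pairs $(u,v)$, with $U<u\le2U$ and $v<u$, for which $(gu,gv)$ is rigid.

Since $m\le2$, we have $\psi_s\le w_s^{1/2}$ for all $s\in S$. For $(u,v)\in\mathcal E$ this gives $\psi_{gu},\psi_{gv}\le u^{-9}\le(4U)^{-4}$. So Lemma 6 applies with $B_u=B_{u\mathbf g}$, and
$$|N_u\cap N_{u'}|\le\min\big(2U,\gcd(u,u')^2\big)\le\sqrt{2U}\,\gcd(u,u').$$
It follows that
$$\sum_{u'}|N_u\cap N_{u'}|\ll U^{3/2}\tau(u)\ll U^{31/20}.$$

Put $\alpha_v=\sqrt{w_{gv}}$, with $w_s=0$ for $s\notin S$. Rigidity gives $\alpha_u\ll U^{1/8}\alpha_v$ for $v\in N_u$. By Cauchy–Schwarz and the inequality $2\alpha_u\alpha_{u'}\le\alpha_u^2+\alpha_{u'}^2$,
$$\begin{aligned}\sum_uw_{gu}t_u&\ll U^{1/8}\sum_{v\le2U}\alpha_v\sum_{u:\,v\in N_u}\alpha_u\\&\le U^{1/8}\Big(\sum_{v\le2U}\alpha_v^2\Big)^{1/2}\Big(\sum_{u,u'}\alpha_u\alpha_{u'}|N_u\cap N_{u'}|\Big)^{1/2}\\&\ll U^{9/10}\sum_{v\le2U}w_{gv}.\end{aligned}$$

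Remove from $A_{u\mathbf g}$ the preimages of these $t_u$ cells under $X\mapsto\mathbf gX$. They have total measure
$$t_u\Big(\frac{2\psi_{gu}}u\Big)^m=2^mg^{1-n}\,\frac{w_{gu}t_u}{u^2}.$$
Sum over $u$, over the $g^{n-1}$ vectors $\mathbf g$ with first coordinate $g$, over $g$, and over $U$. The total measure removed is
$$\ll\sum_{U\ge U_0}U^{-11/10}\sum_{v\le2U}\sum_gw_{gv}\ll w\sum_{U\ge U_0}U^{-1/10}\ll wU_0^{-1/10}.$$
Fix $U_0$ to be an absolute constant so large that this is at most $w$.

The remaining sets $A_{\mathbf q}^*\subset A_{\mathbf q}$ satisfy $\sum\lambda(A^*_{\mathbf q})\ge w$. For parallel vectors whose first coordinates form a rigid pair, they are disjoint. Hence
$$\sum_{\mathbf q,\mathbf r}\lambda(A_{\mathbf q}^*\cap A_{\mathbf r}^*)\ll w+w^2\ll w,$$
and (13) proves the proposition. ∎

*Proof of Theorem 4.* The convergence case is the Borel–Cantelli lemma. In the divergence case we may assume that $\psi\le1/2$. Put $A_{\mathbf q}=\{X:\|\mathbf qX-\gamma_{\mathbf q}\|<\psi(\mathbf q)\}$. By Theorem 2, it suffices to prove that
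$$\lambda\Big(\bigcup_{|\mathbf q|>K}A_{\mathbf q}\Big)\gg1\quad\text{uniformly in }K.\tag{14}$$
In case (b), this is immediate from Proposition 7.

In case (a), we may assume by symmetry that the series diverges over the vectors whose first nonzero coordinate is positive. For each primitive vector $\mathbf r$ of this kind, let
$$Y_{\mathbf r}=\bigcup_{d\ge1,\ d|\mathbf r|>K}A_{d\mathbf r}.$$
Proposition 7 with $n=1$, applied in the variable $\mathbf rX$, gives
$$\lambda(Y_{\mathbf r})\gg\min\Big(1,\sum_{d:\ d|\mathbf r|>K}\psi(d\mathbf r)^m\Big).$$
Thus $\sum_{\mathbf r}\lambda(Y_{\mathbf r})\gg1$. The sets $Y_{\mathbf r}$ are pairwise independent, so (13), applied to a suitable finite subfamily, gives (14). ∎
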